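\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[teo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\lto}{\rightsquigarrow}

\begin{document}
\title{\bf The KPZ Web}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Brownian web couples Brownian motions so that they are independent while apart and coalesce when they meet. We construct and characterize the corresponding coupling of the KPZ fixed point from all initial conditions, which we call the {\em KPZ web}. We prove that it is the scaling limit of TASEP when every position and height carries its own independent clock, and of the discrete time version of that model. This solves the totally asymmetric case of a problem of Dauvergne and Zhang. The limit is not the directed landscape: its surfaces become independent when far apart in height, and they coalesce.
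\end{abstract}

\section*{Introduction}

Attach to each cell $v\in\Z^2$ a clock that rings at the points of a rate one Poisson process, independently for different cells. Let $N_v(\tau)$ be its first ring after time $\tau$. Grow a cluster by filling each cell at the first ring after its left and lower neighbours have both been filled. The filling times solve
\begin{equation}\label{rec}
G(v)=N_v\big(G(v-e_1)\vee G(v-e_2)\big).
\end{equation}
For one initial condition this is the corner growth model, or equivalently the totally asymmetric simple exclusion process (TASEP). Under $1{:}2{:}3$ scaling it converges to the KPZ fixed point \cite{MQR}.

The same clocks also run all initial conditions at once. Two copies that become ready to fill $v$ between the same two rings fill it at the same moment. Copies separated by a ring wait for independent times. On $\Z$ in place of $\Z^2$, the rule $G(j)=N_j(G(j-1))$ produces coalescing random walks, the basic example attracted to the Brownian web \cite{FINR1,FINR2}. On $\Z^2$ the walks become surfaces, which evolve independently where their heights differ and together where they touch. A region of contact has a boundary from which it can be eroded, so two surfaces keep interacting after they meet.

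This is not one of the familiar couplings. In last passage percolation, and in the basic coupling of TASEP, raising the initial condition raises the solution by the same amount, and the joint limit is the directed landscape \cite{DOV,DV,ACH}. Dauvergne and Zhang \cite{DZ} showed that the landscape is the only monotone coupling of the KPZ fixed point with independent increments and this shift property. They predicted that the asymmetric exclusion process with independent clocks has a different limit, driven by a three-dimensional noise, and asked for its construction \cite[Section 1.2]{DZ}. We answer this for TASEP. The partially asymmetric case remains open.

The paper does two things.
\begin{itemize}
\item[(1)] It constructs the limit, the {\em KPZ web}, and characterizes its law (Theorem \ref{char}).
\item[(2)] It proves that \eqref{rec}, in continuous or discrete time, converges to the KPZ web (Theorem \ref{conv} and Corollary \ref{tasep}), and that surfaces of the web started at different heights coalesce (Proposition \ref{coal}).
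\end{itemize}
Ordered surfaces can be built from the bottom up. Each receives a new directed landscape, whose paths are killed when they fall below the previous surface. The main difficulty is that general surfaces cross, and near a crossing there is no bottom surface to start from. We show that crossing surfaces agree on an interval which is unlikely to be short. This gains just enough to prove that the laws of ordered families, forward and backward in time, determine the whole coupling.

The bottom-up construction follows that of coalescing Brownian motions by Arratia \cite{A} and T\'oth and Werner \cite{TW}. The plan of characterizing the limit and then identifying subsequential limits is that of Fontes, Isopi, Newman and Ravishankar \cite{FINR1}. Comparing two candidates by exchanging one thin time slab at a time is the Lindeberg strategy of \cite{DZ}. There it relies on the shift property, which fails here. A different link between the Brownian web and KPZ growth is the Brownian web distance \cite{VV,RVV}. It counts jumps within one web, and its large-scale limit is the directed landscape \cite{DZ}.

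\section{KPZ Web: Characterization}

We use the following facts about the directed landscape $\LL(x,s;y,t)$, $s<t$. Constants $c,C>0$ may change from line to line.
\begin{itemize}
\item[(L1)] \cite{DOV} $\LL$ is continuous, has independent increments in time, and satisfies $\LL(x,s;y,t)=\max_z\{\LL(x,s;z,t')+\LL(z,t';y,t)\}$ for $s<t'<t$. Its law is invariant under translations, under scaling position, time and value by $\lambda^2,\lambda^3,\lambda$, and under $(x,s;y,t)\mapsto(-y,-t;-x,-s)$. The process $\LL(0,0;y,1)+y^2$ is stationary. Its marginal is the GUE Tracy--Widom law, which is continuous with support $\R$. Two given points are a.s.\ joined by a unique geodesic, that is, a continuous path along which $\LL$ is additive.
\item[(L2)] \cite[Corollary 10.7]{DOV} There is a random $\xi\ge1$ with $\P(\xi>u)\le Ce^{-cu^{3/2}}$ such that, for all $x,y$ and $0\le s<t\le2$,
\[
\Big|\LL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le \xi\,(t-s)^{1/3}\log^2\frac{6+|x|+|y|}{t-s}.
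\]
\item[(L3)] \cite{D} On each interval $[0,d]$, the law of $\LL(0,0;\cdot,1)-\LL(0,0;0,1)$ has a bounded density with respect to Brownian motion of variance $2$.
\item[(L4)] The values of $\LL$ are positively associated. This is Harris' inequality for last passage percolation, passed to the limit in (L5) below.
\end{itemize}
We write $f\diamond\LL_{s,t}(y)=\sup_{x\in\Q}\{f(x)+\LL(x,s;y,t)\}$. This is the KPZ fixed point started from $f$ \cite{NQR}.

We now choose the space in which the web lives. A {\em point} is a triple $p=(x,s,a)\in\Q^3$ of position, time and height. A {\em flow} is a relation $p\to q$ between points, with $q$ later than $p$, which is transitive and is preserved when $p$ is raised or $q$ is lowered. It means that a surface which reaches up to $p$ will later reach up to $q$. The set $\HH$ of flows is a closed subset of a countable product of copies of $\{0,1\}$, and so is compact. The {\em dual} of a flow relates $p$ to $q$ when $-q\to-p$.

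For sets of points, $A\to B$ means that $p\to q$ for some $p\in A$ and $q\in B$. The {\em surface} of a set $A$ of points with a common time $s$ is
\[
h_A(y,t)=\sup\{b:A\to(y,t,b)\}.
\]
For $f:\Q\to[-\infty,\infty)$ let $\Phi_{s,t}f=h_A(\cdot,t)$ with $A=\{(x,s,a):a<f(x)\}$. These maps are monotone, and $\Phi(f\vee g)=\Phi f\vee\Phi g$. The restriction $f|_J$ is understood to be $-\infty$ off $J$.

Next we describe the law of ordered surfaces. Let $A_1,\dots,A_m$ be finite sets of points with time $s$. Discard each point of $A_k$ that is not strictly higher than all points of $A_1\cup\dots\cup A_{k-1}$ in its position. Take independent directed landscapes $\LL_1,\dots,\LL_m$. A {\em trajectory} of $\LL_k$ is a pair of continuous functions $(\gamma,\varphi)$ on $[s,t]$ with
\[
\varphi(t'')-\varphi(t')\le\LL_k(\gamma(t'),t';\gamma(t''),t'')\qquad(t'<t'').
\]
Put $h_0\equiv-\infty$. For rational $y$ and $t>s$ let
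\begin{equation}\label{nest}
h_k(y,t)=h_{k-1}(y,t)\vee\sup\varphi(t),
\end{equation}
where the supremum is over trajectories of $\LL_k$ with
\[
(\gamma(s),s,\varphi(s))\in A_k,\qquad\gamma(t)=y,\qquad\varphi(t')\ge h_{k-1}(\gamma(t'),t')\ \text{ for }s<t'\le t.
\]
Proposition \ref{ordered} below, whose proof uses no result of this section, shows that $h_k$ a.s.\ has a continuous extension. This extension is used in the next step of \eqref{nest}. The proposition also shows that $h_k$ has the law of the maximum of $a+\LL(x,s;\cdot,\cdot)$ over $(x,s,a)\in A_1\cup\dots\cup A_k$.

\begin{teo}\label{char}
There is exactly one law on $\HH$, that of the {\em KPZ web}, with the following properties.
\begin{itemize}
\item[(i)] For the flow and for its dual, the surfaces of $A_1,\ A_1\cup A_2,\dots,\ A_1\cup\dots\cup A_m$ are jointly distributed as $(h_1,\dots,h_m)$ in \eqref{nest}.
\item[(ii)] For each rational $t$, the restrictions of the flow to times $\le t$ and to times $\ge t$ are independent. The law is invariant under rational translations of position and height.
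\item[(iii)] For the flow and for its dual, two surfaces cross at most once. That is, if $p_1,p_2$ have the same time and $p_1$ is to the left of $p_2$, there are a.s.\ no $t$ and $y<y'$ with $h_{p_2}(y,t)>h_{p_1}(y,t)$ and $h_{p_1}(y',t)>h_{p_2}(y',t)$.
\item[(iv)] The flow is local. Let $I_1,\dots,I_k$ be bounded intervals with disjoint $\ell$-neighbourhoods. For $i\le m$, let $A^i_j$ and $B^i_j$ be finite sets of points with positions in $I_j$ and times $s$ and $t$ respectively. Then the events $E_j=\{A_j^i\not\to B_j^i\text{ for all }i\}$ satisfy
\[
\Big|\P\Big(\bigcap_jE_j\Big)-\prod_j\P(E_j)\Big|\le2m\sum_j\pi_j .
\]
Here $\pi_j$ is the probability that some geodesic of $\LL$ between rational points of $I_j\times\{s\}$ and $I_j\times\{t\}$ reaches distance $\ell$ from $I_j$.
\end{itemize}
\end{teo}

\begin{rmk}\label{inv}
By uniqueness, the KPZ web has the same law as its dual. It is also invariant under time translations and under $(x,s,a)\mapsto(\lambda^2x,\lambda^3s,\lambda a)$ for rational $\lambda>0$.

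To see the role of height, take $A_1=\{(0,0,0)\}$ and $A_2=\{(0,0,a)\}$ in \eqref{nest}. For all large $a$, the geodesic of $\LL_2$ to a given $(y,t)$ is an admissible trajectory, and $h_2(y,t)=a+\LL_2(0,0;y,t)$. So the two surfaces become independent as $a\to\infty$. In the directed landscape they would differ by exactly $a$.
\end{rmk}

Existence is proved in Section \ref{sec2}. For uniqueness we need two lemmas about a random flow satisfying (i)--(iv). Times at which the flow is evaluated are always rational.

\begin{lem}\label{basic}
\begin{itemize}
\item[(a)] Property (i) determines the joint law of the surfaces of any finite nested family of sets, which need not be finite sets. In particular $\Phi_{s,t}f$ has the law of $f\diamond\LL_{s,t}$. Property (iv) extends to infinite sets.
\item[(b)] If $A$ has time $s<t<t'$, then a.s.\ $h_A(\cdot,t')=\Phi_{t,t'}h_A(\cdot,t)$.
\item[(c)] As $(p',q')$ tends to $(p,q)$, the probability that exactly one of $p\to q$ and $p'\to q'$ holds tends to $0$.
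\item[(d)] For functions $f,g,\psi$ and $J\subset\Q$,
\[
\P\big(\Phi_{s,t}g>\Phi_{s,t}f\vee\psi\text{ somewhere on }J\,\big|\,\Phi_{s,t}f\big)\le\P\big(g\diamond\LL_{s,t}>\psi\text{ somewhere on }J\big).
\]
\end{itemize}
\end{lem}

\begin{proof}
For (a), exhaust the countable sets by finite ones. In (b), transitivity gives ``$\ge$'', and the two sides have the same law by (a), (ii) and (L1).

For (c), write $p=(x,s,a)$ and $q=(y,t,b)$, and put
\[
p^\pm=(x,s\mp\eta^4,a\pm\eta),\qquad q^\pm=(y,t\pm\eta^4,b\mp\eta).
\]
If $p',q'$ are close enough to $p,q$, then $p^+\to p'\to p^-$ and $q^-\to q'\to q^+$ with probability $1-o_\eta(1)$. On this event, $p^-\to q^-$ implies $p'\to q'$, which implies $p^+\to q^+$. The same holds for $(p,q)$. The probabilities of $p^-\to q^-$ and $p^+\to q^+$ differ by $o_\eta(1)$, by (a) and (L1).

In (d), first replace the sets of points below $f$ and $g$ by finite subsets $A_1,A_2$. The bound then holds by (i), since \eqref{nest} gives $h_2\le h_1\vee(g\diamond\LL_2)$ with $\LL_2$ independent of $h_1$. Multiply it by a bounded continuous nonnegative function of finitely many values of $h_{A_1}$ and take expectations. Then let $A_1$, and afterwards $A_2$, increase to the full sets.
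\end{proof}

The surfaces used below are a.s.\ continuous at each time after their start, and we extend them to $\R$. Let $h^1,h^2$ be the surfaces of $(x_1,0,a_1)$ and $(x_2,0,a_2)$, where $x_1<x_2$. By (L2), at any time $t>0$ we have $h^1>h^2$ far to the left and $h^2>h^1$ far to the right. By (iii),
\[
Z_t=\{w:\ h^1(\cdot,t)\ge h^2(\cdot,t)\text{ on }(-\infty,w],\quad h^2(\cdot,t)\ge h^1(\cdot,t)\text{ on }[w,\infty)\}
\]
is a nonempty compact interval, on which the two surfaces agree. We call it their {\em contact interval}.

\begin{lem}\label{contact}
For each rational $\eta>0$ there are $C$ and $\alpha\in(0,1]$ such that $\P(|Z_t|\le L)\le CL^\alpha$ for all $t\in[\eta,1]$ and $L>0$.
\end{lem}

\begin{proof}
Let $\beta=1/100$. Put $\tau_k=(\beta\eta/8)\theta^k$, where $\theta\in(0,1/8)$ is a small rational constant chosen below. Given $K$, define $t_k$, $k\ge0$, by $t_{k+1}=t_k+\tau_k$ and $t_K=t$. Then $t_0\ge\eta/2$. Let $\F_k$ be generated by the flow up to time $t_k$.

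At step $k$ we measure time, position and height in the units $\tau_k,\tau_k^{2/3},\tau_k^{1/3}$. In these units, let $Y_k(w)\ge0$ be the least number such that
\[
|h^i(w+x,t_k)-h^i(w,t_k)|\le Y_k(w)^2+\beta x^2\qquad(x\in\R,\ i=1,2).
\]

{\em One step.} Let $w$ be $\F_k$-measurable, let $u\ge1$, and put $Y=Y_k(w)$ and $D=10(Y+u)$. We claim that, for a constant $C_1$, the following hold with conditional probability at least $1-Ce^{-u}$:
\begin{itemize}
\item[(A)] $Y_{k+1}(w')\le Y/2+C_1u$ whenever $|w'-w|\le D$;
\item[(B)] if $w\in Z_{t_k}$, then $Z_{t_{k+1}}$ meets $[w-D,w+D]$;
\item[(C)] if $Z_{t_k}\supset[w-\zeta,w+\zeta]$ with $\zeta\ge2D$, then $Z_{t_{k+1}}\supset[w-\zeta/2,w+\zeta/2]$.
\end{itemize}
Write $h^i$ and $h^i_+$ for the profiles at times $t_k$ and $t_{k+1}$. Shift so that $w=0$ and $h^i(0)=0$. When $w\in Z_{t_k}$, the two vertical shifts are equal. Let $\zeta$ be maximal with $[-\zeta,\zeta]\subset Z_{t_k}$, or $\zeta=0$ if $0\notin Z_{t_k}$.

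Apply $\Phi_{t_k,t_{k+1}}$ to the four functions $f=h^1$, $h^2$, $h^2|_{(\zeta,\infty)}$, $h^1|_{(-\infty,-\zeta)}$. By Lemma \ref{basic}(a), each result can be represented through a landscape of its own. So by (L2), outside an event of conditional probability $Ce^{-u}$, each has the form
\[
y\mapsto\sup_x\{f(x)-(x-y)^2+\rho(x,y)\},\qquad|\rho(x,y)|\le u(1+|x|+|y|).
\]
The term $x=y$ gives $h^i_+(y)\ge-Y^2-\beta y^2-u(1+2|y|)$. Suppose that
\begin{equation}\label{far}
d:=|x-y|\ge|y|\vee D.
\end{equation}
Then the term of $x$ in any of the four suprema, minus this lower bound, is at most $2Y^2+5\beta d^2-d^2+u(2+5d)$, which is negative.

If $0\in Z_{t_k}$, then $h^2\le h^1$ on $(-\infty,\zeta]$, so $h^2_+\le h^1_+\vee\Phi(h^2|_{(\zeta,\infty)})$. Condition \eqref{far} holds for all $x>\zeta$ when $y\le-D$. It also holds for all $x>\zeta$ when $\zeta\ge2D$ and $y\le\zeta/2$. At such $y$ we get $h^2_+(y)\le h^1_+(y)$. With the mirror statement, this proves (B) and (C).

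For (A), the maximizer $x$ for $h^i_+(y)$ satisfies $|x-y|\le|y|\vee D$. Use the same $x$ to bound $h^i_+(y')$ from below. If one of $y,y'$ equals $w'$ and $v=|y-y'|$, this gives
\[
h^i_+(y)-h^i_+(y')\le v(2D+3v)+u(2+6D+6v)\le C(v^2+Dv+uD).
\]
Changing to the units of step $k+1$, we obtain for small $\theta$
\[
Y_{k+1}(w')^2\le\theta^{-1/3}\sup_{v\ge0}\big\{C(v^2+Dv+uD)-\beta v^2/\theta\big\}\le C\theta^{2/3}D^2+C\theta^{-1/3}uD .
\]
Fix $\theta$ so small that the right side is at most $Y^2/4+C_1^2u^2$ for some $C_1$. This proves (A).

{\em Most steps are regular.} Let $w_0$ be the left end of $Z_{t_0}$, and let $w_{k+1}$ be the point of $Z_{t_{k+1}}$ nearest to $w_k$. Let $\xi$ be the larger of the constants in (L2) for landscapes representing $h^1$ and $h^2$. Then $|w_0|\le C\xi^{3/2}$. Since $\tau_0\le\beta t_0/2$, also $Y_0(w_0)\le C\xi^{3/2}$, so $Y_0(w_0)$ has an exponential tail.

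By (A) and (B), $Y_{k+1}(w_{k+1})\le Y_k(w_k)/2+C_1u_k$, where $u_k$ is $\F_{k+1}$-measurable and has a uniform exponential tail given $\F_k$. Thus for a large constant $M$,
\[
\P\Big(\sum_{k<K}Y_k(w_k)>MK/2\Big)\le Ce^{-cK}.
\]
Call $k$ {\em regular} if $Y_k(w_k)\le M$. Outside the last event, at least $K/2$ of the steps $k<K$ are regular.

{\em Creating contact.} Let $k$ be regular, and normalize as above around $w=w_k$. We claim that, for some $c_0>0$ and every $j\ge1$,
\begin{equation}\label{create}
\P\big(Z_{t_{k+j}}\supset[-1,1]\,\big|\,\F_k\big)\ge c_0
\end{equation}
in the units of step $k$. Write $\Phi=\Phi_{t_k,t_{k+j}}$. Its duration $T$ lies in $[1,2]$. Let $f(x)=-M^2-\beta x^2$ and $W=\Phi f$. Since $f\le h^1\wedge h^2$, both new profiles lie above $W$. Put $\psi(y)=H-y^2/3$.

We have $h^2(x)\le M^2+\beta x^2$. So by (L2), for a large constant $H$, the function $h^2|_{(0,\infty)}\diamond\LL_{0,T}$ lies below $\psi$ on $(-\infty,1]$ with probability at least $2/3$. The mirror statement holds for $h^1$. By Lemma \ref{basic}(d), given $W$, with probability at least $1/3$ we have both
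\[
\Phi(h^2|_{(0,\infty)})\le W\vee\psi\ \text{ on }(-\infty,1],\qquad\Phi(h^1|_{(-\infty,0)})\le W\vee\psi\ \text{ on }[-1,\infty).
\]
If also $W\ge\psi$ everywhere, then $\Phi h^2\le\Phi h^1$ on $(-\infty,1]$ and $\Phi h^1\le\Phi h^2$ on $[-1,\infty)$. This is the event in \eqref{create}.

It remains to bound $\P(W\ge\psi)$ from below. It is at least the probability that $\LL(y,0;y,T)\ge\psi(y)-f(y)$ for all $y$. Outside a large interval, this holds with probability at least $1/2$ by (L2). On each sufficiently short subinterval it holds with positive probability, by continuity and the unbounded support in (L1). Now apply (L4). The bounds are uniform in $T$ by scaling, and \eqref{create} follows.

{\em Keeping contact.} By (A) with $w'=w$, we have $\E[Y_{k+j}(w)\mid\F_k]\le M+C$. Choose $M'$, independent of $j$, such that $Y_{k+j}(w)>M'$ has conditional probability at most $c_0/2$. A {\em trial} started at the regular step $k$ has the following stages.
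\begin{itemize}
\item Stage $0$ lasts $j$ steps. It succeeds if the event in \eqref{create} occurs and $Y_{k+j}(w)\le M'$.
\item Stage $i\ge1$ lasts one step. It succeeds if (A) and (C) hold for the same centre $w$ with $u=B+i$.
\end{itemize}
The trial fails at its first unsuccessful stage. Choose $B$ with $\sum_{i\ge1}Ce^{-B-i}\le c_0/4$.

Suppose the stages before $i\ge1$ have succeeded. Then by induction, in the current units, $Y(w)\le M'+2C_1(B+i)$, and the contact interval extends at least $2^{i-1}\theta^{-2j/3}$ to each side of $w$. Indeed, fix $j$ so large that this distance is at least $2D$ for every $i$. Then (C) applies, and the change of units multiplies the resulting half-width by $\theta^{-2/3}\ge4$. Hence a trial that starts by step $K-j$ and never fails gives $|Z_t|\ge2\tau_K^{2/3}$.

A trial fails with conditional probability at most $1-c_0/4$, and the duration of a failed trial has a uniform exponential tail. So for a small $\lambda>0$,
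\[
\E\big[e^{\lambda\cdot\mathrm{duration}};\ \text{failure}\,\big|\,\F_k\big]\le1-c_0/8 .
\]
Start a trial at the first regular step, and after each failure start again at the next regular step. The total duration of the failed trials then has an exponential tail. These trials cover all regular steps before the first trial that never fails. Therefore $\P(|Z_t|<2\tau_K^{2/3})\le Ce^{-cK}$ for every $K$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem \ref{char}]
Let $\mu,\mu'$ satisfy (i)--(iv). By (ii) and Lemma \ref{basic}(b), it suffices to compare the relations between two fixed times. We take these to be $0$ and $1$; other choices only change constants. By inclusion and exclusion, we must show that both laws give the same probability to
\begin{equation}\label{event}
\{p_i\not\to q_i\text{ for }i=1,\dots,m\},
\end{equation}
for points $p_i=(x_i,0,a_i)$ and points $q_i$ with time $1$.

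{\em The interpolation.} Fix small rationals $\kappa,\eta>0$, and let $r$ be small with $(1-2\eta)/r$ an integer. Translate all the $q_i$ by one random vector $(x^*,0,a^*)$, uniform on a rational grid in $[0,\kappa]^2$ of spacing at most $r$. Take independent flows with laws $\mu$ and $\mu'$. Let $h^i_t$ be the surface of $p_i$ at time $t$ in the first flow. In the second flow, let
\[
g^i_t(x)=\inf\{a:(x,t,a)\to q_i+(x^*,0,a^*)\}.
\]
This is a reflected surface of the dual. By (ii), we may take $(g^i_t)_i$ to be the translate by $(x^*,a^*)$ of a family independent of $(x^*,a^*)$. Define
\[
F(t)=\P\big(h^i_t\le g^i_t\text{ on }\R\text{ for all }i\big).
\]
If the two laws were equal, $F(t)$ would be the probability of the translated event \eqref{event}, by Lemma \ref{basic}(b).

By (L1) and (L2), the events $\{h^i_\eta\le g^i_\eta\}$ and $\{a_i\le g^i_\eta(x_i)\}$ differ with probability $o_\eta(1)$. The second event involves only the second flow. Hence $F(\eta)$ is within $o_\eta(1)$ of the $\mu'$-probability of the translated event. In the same way, $F(1-\eta)$ is within $o_\eta(1)$ of its $\mu$-probability. We will show that
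\begin{equation}\label{goal}
|F(t+r)-F(t)|=o(r)\qquad\text{uniformly for }\eta\le t\le1-\eta-r.
\end{equation}
Letting $r$, $\eta$ and $\kappa$ tend to $0$, in this order, then finishes the proof by Lemma \ref{basic}(c).

Write $h^i=h^i_t$ and $g^i=g^i_{t+r}$. Let $A^i$ be the set of points at time $t$ strictly below $h^i$, and $B^i$ the set of points at time $t+r$ strictly above $g^i$. Let $Q$ and $Q'$ be the probabilities under $\mu$ and $\mu'$, for these given sets, that $A^i\not\to B^i$ for all $i$. Lemma \ref{basic}(b) for the first flow and for the dual of the second gives
\[
F(t+r)-F(t)=\E[Q-Q'].
\]

{\em Regularity of the profiles.} Let $\alpha$ be an exponent that works in Lemma \ref{contact} for all pairs $p_i,p_j$ in different positions. Put
\[
\Lambda=r^{-\alpha/20},\qquad\eps=\Lambda r^{1/3},\qquad\ell=\Lambda r^{2/3},\qquad L=\Lambda^3r^{2/3}.
\]
Call a quantity {\em negligible} if it is smaller than every power of $r$. Let $\Delta^i=h^i-g^i$ and $S=\{x:\max_i\Delta^i(x)\ge-\eps\}$. Outside an event of negligible probability, the following hold.
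\begin{itemize}
\item[(R1)] $h^i(x)\le\Lambda-x^2/2$ and $g^i(x)\ge-\Lambda+x^2/2$ for all $x$ and $i$. In particular $S\subset[-\Lambda,\Lambda]$.
\item[(R2)] On $[-2\Lambda,2\Lambda]$, each $h^i$ and $g^i$ varies by at most $\Lambda^{1/4}(d+r)^{1/2}+C\Lambda d$ between points at distance $d$.
\item[(R3)] Either $\sup\Delta^i>\eps$ for some $i$, or every interval of length $L$ contains an interval of length $10\ell$ disjoint from $S$.
\end{itemize}
Here (R1) follows from (L2). By (L1) and (L3), on a unit interval each profile is a deterministic function of slope $O(1+|x|)$ plus a process whose increments have a bounded density with respect to Brownian motion. This gives (R2).

Suppose (R1) and (R2) hold but (R3) fails. Then there are $N=\lfloor\Lambda^2/20\rfloor$ consecutive points of the grid $10\ell\Z$, at each of which some $|\Delta^i|$ is at most $2\eps$. So a single $\Delta^i$ has at least $N/m$ such points. Condition on $h^i$ and on the translation, and replace the increments of $g^i$ by Brownian ones plus a deterministic function, at the cost of a constant factor.

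Start from any grid point. The expected number of the next $N$ grid points at which $\Delta^i$ lies in prescribed intervals of length $8\eps$ is at most
\[
C\sum_{j\le N}\frac{\eps}{\sqrt{j\ell}}\le C\Lambda^{3/2}.
\]
By the Markov property, this number has an exponential tail on the scale $\Lambda^{3/2}$. It therefore reaches $N/m-1$ with probability at most $Ce^{-c\sqrt\Lambda}$. A union bound over the grid points in $[-2\Lambda,2\Lambda]$ proves (R3).

{\em Splitting the slab.} Fix profiles satisfying (R1)--(R3). For $X,X'\subset\R$, the probability under either law that the part of $A^i$ over $X$ is related to the part of $B^i$ over $X'$ equals
\begin{equation}\label{single}
\P\big(h^i(x)+\LL(x,t;y,t+r)>g^i(y)\text{ for some rational }x\in X,\ y\in X'\big).
\end{equation}
If $\sup\Delta^i>\eps$ for some $i$, this shows that $Q$ and $Q'$ are both negligible. So assume that $\sup\Delta^i\le\eps$ for all $i$.

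Split $S$ at all its gaps of length at least $10\ell$. Let $I_1,\dots,I_k$ be the open $\ell$-neighbourhoods of the convex hulls of the pieces. By (R3) they have length at most $2L$. Their $\ell$-neighbourhoods are disjoint, and $k\le C\Lambda/\ell$.

The event $\xi>\sqrt\Lambda$ in (L2) has negligible probability. Off this event, the error in (L2) is at most $\eps/4$ for positions in $[-3\Lambda,3\Lambda]$ and times in $[t,t+r]$. By (R2), for $|x|,|y|\le\Lambda$ we then have
\[
h^i(x)+\LL(x,t;y,t+r)-g^i(y)\le\Delta^i(x)+\frac\eps2-\frac{(x-y)^2}{2r}.
\]
Since $\ell^2/r=\Lambda\eps$, this is negative unless $x\in S$ and $|x-y|<\ell$. If $|x|\vee|y|>\Lambda$, the left side is negative by (R1) and (L2). The complement of $\bigcup_jI_j\times I_j$ is a union of at most $(2k+1)^2$ rectangles $X\times X'$, and \eqref{single} is negligible for each of them.

The numbers $\pi_j$ in (iv) are negligible too. Indeed, off the same event, a path between two points of $I_j$ that reaches distance $\ell$ from $I_j$ loses at least $4\ell^2/r-\eps>0$ against the value of $\LL$. By (iv), up to negligible errors,
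\[
Q=\prod_jQ_j,\qquad Q'=\prod_jQ'_j,
\]
where $Q_j,Q'_j$ are defined like $Q,Q'$ from the parts of $A^i$ and $B^i$ over $I_j$.

If the functions $h^i$ are totally ordered on $I_j$, then the parts of the $A^i$ are nested, and $Q_j=Q_j'$ by Lemma \ref{basic}(a). If the $g^i$ are totally ordered on $I_j$, the same follows from the dual. Thus $Q-Q'$ is negligible unless some $I_j$ is {\em bad}, meaning that neither family is totally ordered on it.

{\em Bad intervals are rare.} Surfaces started in the same position are ordered. So a bad interval contains the contact interval $Z$ of two of the $h^i$, and the contact interval $\hat Z$ of two of the $g^i$. Its existence also forces $S\ne\emptyset$. Hence, for one of boundedly many choices of the two pairs and of an index $i$,
\[
|Z|\le2L,\qquad|\min Z-\min\hat Z|\le2L,\qquad|\sup\Delta^i|\le\eps.
\]
Given everything except $a^*$, the third condition has probability at most $C\eps/\kappa$. The first two conditions do not involve $a^*$. Given everything except $(x^*,a^*)$, the second has probability at most $CL/\kappa$. The first has probability at most $CL^\alpha$ by Lemma \ref{contact}. Altogether a bad interval occurs with probability at most
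\[
C\kappa^{-2}\eps L^{1+\alpha}\le C\kappa^{-2}\Lambda^7r^{1+2\alpha/3}=o(r).
\]
This proves \eqref{goal}.
\end{proof}

\begin{rmk}
Without Lemma \ref{contact}, the last bound would be of order $\eps L$, which is slightly larger than $r$. The lemma is where we use that surfaces stick. For two independent KPZ fixed points, a crossing would not open into an interval of contact.
\end{rmk}

\section{Convergence to the KPZ Web}\label{sec2}

Since $\HH$ is compact, a sequence of random flows converges in distribution to the KPZ web as soon as all its subsequential limits satisfy (i)--(iv). We check this for \eqref{rec}, which also proves existence in Theorem \ref{char}. We allow two kinds of clocks: rate one Poisson processes, or Bernoulli subsets of $\Z$ with a fixed density in $(0,1)$. The second kind gives TASEP with parallel updates in discrete time.

A {\em lattice point} is a pair $(v,\tau)$ of a cell and a time, with $\tau\in\Z$ in the Bernoulli case. Its surface is the solution of \eqref{rec} on the cells of $v+\Z_{\ge0}^2$, with $G(v)=N_v(\tau)$ and $G=-\infty$ elsewhere. Write $(v,\tau)\lto(v',\tau')$ if $G(v')>\tau'$. This says that if $v$ is unfilled at time $\tau$, then $v'$ must be unfilled at time $\tau'$. The relation is transitive, and it is preserved when $\tau$ is increased or $\tau'$ is decreased.

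Each $N_v$ is nondecreasing, so it commutes with maxima. Hence the surface of a set of lattice points, defined as the maximum of their surfaces, again solves \eqref{rec}. For the same reason, $(v,\tau)\lto(v',\tau')$ holds exactly when
\begin{equation}\label{sym}
\begin{gathered}
\text{there is an up-right path }v=v_0,\dots,v_k=v'\text{ admitting no sequence}\\
\tau<\rho_0<\dots<\rho_k\le\tau'\text{ in which each }\rho_j\text{ is a ring of }v_j.
\end{gathered}
\end{equation}

Give $(v,\tau)$, with $v=(i,j)$, the {\em scaled coordinates}
\[
x=\frac{i-j}{2c_2n^{2/3}},\qquad s=\frac{i+j}{2n},\qquad a=\frac{\tau-c_1ns}{c_3n^{1/3}}.
\]
The constants come from the following theorem of Dauvergne and Vir\'ag \cite{DV}, stated after a linear change of coordinates.
\begin{itemize}
\item[(L5)] Give the cells i.i.d.\ weights distributed as $N_v(0)$. Let $T(v,v')$ be the largest weight of an up-right path from $v$ to $v'$. There are $c_1,c_2,c_3>0$ such that $(T(v,v')-c_1n(t-s))/(c_3n^{1/3})$, as a function of the scaled coordinates $(x,s;y,t)$ of $v,v'$, converges in law to $\LL$, uniformly on compact subsets of $\{s<t\}$. Jointly with this, the rescaled geodesics between given points converge uniformly to those of $\LL$. For Poisson clocks, $(c_1,c_2,c_3)=(4,2^{2/3},2^{4/3})$.
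\end{itemize}
Single weights are $O(\log n)$ in any bounded scaled region, with high probability, and we ignore them in the limits below.

For $p=(x,s,a)$, let $p_n$ be the lattice point with cell
\[
\big(\lfloor sn\rfloor+\lfloor c_2n^{2/3}x\rfloor,\ \lfloor sn\rfloor-\lfloor c_2n^{2/3}x\rfloor\big)
\]
and time $\lfloor c_1ns+c_3n^{1/3}a\rfloor$. Let $X_n$ be the random flow that relates $p$ to $q$ when $p_n\lto q_n$.

\begin{teo}\label{conv}
For Poisson clocks and for Bernoulli clocks, $X_n$ converges in distribution in $\HH$ to the KPZ web as $n\to\infty$.
\end{teo}

The main step is the limit of ordered surfaces. Take $A_1,\dots,A_m$ as in \eqref{nest}. Let $G^k$ be the surface of the lattice points corresponding to $A_1\cup\dots\cup A_k$, and let $G^0\equiv-\infty$.

\begin{prop}\label{ordered}
The functions $h_k$ in \eqref{nest} a.s.\ extend continuously to $\R\times(s,\infty)$. Each has the law of the maximum of $a+\LL(x,s;\cdot,\cdot)$ over $(x,s,a)\in A_1\cup\dots\cup A_k$. In scaled coordinates, $(G^1,\dots,G^m)$ converges in law to $(h_1,\dots,h_m)$, locally uniformly.
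\end{prop}

\begin{proof}
Write $G^k(v)=N_v(\sigma^k(v))$, where $\sigma^k(v)$ is the time at which $v$ becomes ready. We use two fields of weights for each $k$.
\begin{itemize}
\item Let $\tilde\omega^k(v)=G^k(v)-\sigma^k(v)$.
\item Let $\omega^k(v)=\tilde\omega^k(v)$ when $\sigma^k(v)\ge G^{k-1}(v)$.
\end{itemize}
In all other cases, including $\sigma^k(v)=-\infty$, use independent auxiliary weights.

Reveal the cells one antidiagonal at a time, and within a cell reveal $G^1,\dots,G^m$ in order. By lack of memory, each $\tilde\omega^k$ is i.i.d., and $G^k$ is an ordinary last passage profile for this field. When $\sigma^k(v)\ge G^{k-1}(v)$, the rings of $v$ after $\sigma^k(v)$ have not yet been examined. So $\omega^1,\dots,\omega^m$ are {\em independent} i.i.d.\ fields. Since $\sigma^k\ge\sigma^{k-1}$,
\begin{equation}\label{fresh}
G^k(v)=\begin{cases}G^{k-1}(v)&\text{if }\sigma^k(v)<G^{k-1}(v),\\ \sigma^k(v)+\omega^k(v)&\text{otherwise.}\end{cases}
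\end{equation}

By (L5), any subsequence has a further subsequence along which the last passage times of all $2m$ fields converge jointly, together with their geodesics between rational points. By Skorokhod's theorem we may assume the convergence is almost sure. Call the limiting landscapes $\LL_k$ and $\tilde\LL_k$. The $\LL_k$ are independent. The rescaled $G^k$ converges locally uniformly to the continuous function
\[
\tilde h_k=\max\{a+\tilde\LL_k(x,s;\cdot,\cdot):(x,s,a)\in A_1\cup\dots\cup A_k\}.
\]
It suffices to show, by induction on $k$, that $\tilde h_k(z)=h_k(z)$ a.s.\ at each rational $z=(y,t)$. (The supremum in \eqref{nest} is universally measurable, being a supremum over a Borel set of trajectories.) So assume that $h_{k-1}=\tilde h_{k-1}$.

{\em Upper bound.} Suppose that $\tilde h_k(z)>h_{k-1}(z)$. If $G^k>G^{k-1}$ at a cell, then \eqref{fresh} shows that $\sigma^k\ge G^{k-1}>\sigma^{k-1}$ there. So $\tilde\omega^k=\omega^k$ at that cell, and $G^k>G^{k-1}$ at any predecessor that realizes $\sigma^k$. For large $n$, both properties therefore hold along the whole $\tilde\omega^k$-geodesic that realizes $G^k$ at $z$, and this geodesic starts in $A_k$.

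Along a subsequence, it converges to a geodesic $\gamma$ of $\tilde\LL_k$. The heights along it converge to a continuous function $\varphi$ with $\varphi(t)=\tilde h_k(z)$. We have $\varphi\ge h_{k-1}$ along $\gamma$. The increments of $\varphi$ are limits of $\omega^k$-weights of paths, so they are bounded by $\LL_k$. Thus $(\gamma,\varphi)$ is admissible in \eqref{nest}, and $\tilde h_k(z)\le h_k(z)$.

{\em Lower bound.} Fix $\delta>0$. Let $G^{k,\delta}$ solve \eqref{fresh} with the same $G^{k-1}$ and $\omega^k$, but with $A_k$ raised by $\delta$. It has the law of the lattice surface of these modified points. We claim that, in scaled coordinates,
\begin{equation}\label{lower}
h_k(z)\le\liminf_nG^{k,\delta}(z)\qquad\text{a.s.}
\end{equation}
By Fatou's lemma and (L5), this makes $h_k(z)$ stochastically smaller than $\tilde h_k(z)+\delta$. Letting $\delta\downarrow0$ and using the upper bound then completes the induction.

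Extend $h_{k-1}$ to time $s$ by the greatest starting height in each position, or by $-\infty$ if there is none. The extension $\bar h$ is upper semicontinuous by (L2). We also have
\begin{equation}\label{usc}
\limsup_nG^{k-1}(v_n)\le\bar h(z')\qquad\text{whenever the scaled cells $v_n$ converge to }z'.
\end{equation}
This needs proof only for $z'=(x',s)$. Continuing a path from $v_n$ to $z''=(x',s+\eta)$ bounds the left side by $\bar h(z'')-\tilde\LL_{k-1}(z';z'')$. By (L2) this tends to $\bar h(z')$ as $\eta\downarrow0$.

Let $(\gamma,\varphi)$ be admissible, starting from $(x,s,a)$. Then $\varphi\ge\bar h$ along $\gamma$, including at time $s$. Choose rational times $s=t_0<\dots<t_N=t$ with small mesh. Choose rational points $z_j$ at these times, with $z_0=(x,s)$ and $z_N=z$, so close to the graph of $\gamma$ that
\[
\LL_k(z_j;z_{j+1})\ge\varphi(t_{j+1})-\varphi(t_j)-\delta/(4N).
\]
Join them by geodesics of $\LL_k$. Let $o(1)$ denote quantities that tend to $0$ with the mesh, uniformly in $j$.

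If $w$ lies on the geodesic from $z_j$ to $z_{j+1}$, then $\LL_k(w;z_{j+1})\le o(1)$ by (L2). Hence $\LL_k(z_j;w)\ge-o(1)$, and (L2) now shows that $w$ is within $o(1)$ of $z_j$. So the length of the joined path up to $w$ is at least $\varphi(t_j)-a-\delta/4-o(1)$. By upper semicontinuity and compactness, $\bar h(w)\le\varphi(t_j)+o(1)$. For a fine mesh, the height $a+\delta$ plus the accumulated length thus exceeds $\bar h+\delta/2$ along the whole path.

The corresponding $\omega^k$-geodesics converge uniformly, and so do their accumulated weights. (In the first half of a geodesic, write the accumulated weight as the total minus the weight that remains. Then only passage times over macroscopic intervals occur.) By \eqref{usc}, for large $n$ the joined lattice path reaches each of its cells with a height that is at least $G^{k-1}$ there. By \eqref{fresh} and induction along the path, $G^{k,\delta}(z)$ is at least its final height. That height converges to a limit exceeding $\varphi(t)$, which proves \eqref{lower}.
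\end{proof}

\begin{proof}[Proof of Theorem \ref{conv} and of existence in Theorem \ref{char}]
The proof of Lemma \ref{basic}(c) uses only transitivity and the probabilities of single relations. These converge by (L5), so the proof applies on the lattice. It shows that {\em rounding is harmless}: if $p_n,q_n$ are replaced by other lattice points whose scaled coordinates have the same limits, then the relation between them changes with probability $o(1)$.

Consider any subsequential limit of $X_n$. The reflection $(v,\tau)\mapsto(-v,-\tau)$ preserves the law of the clocks and reverses the relation \eqref{sym}, up to a time shift by one unit in the Bernoulli case. So the limit has the same law as its dual. Property (i) now follows from Proposition \ref{ordered}.

For (ii), translations of position and height are lattice symmetries up to rounding. After moving the points with time $\ge t$ up by one antidiagonal, the two restrictions use disjoint sets of clocks.

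For (iii), let $G$ and $G'$ be the surfaces of two lattice points on one antidiagonal, the first to the left of the second. If $G>G'$ at a cell, then by monotonicity of $N_v$ also $G>G'$ at the predecessor that maximizes $G$. Thus $G>G'$ along a whole path back to the first starting cell. The same holds with the roles exchanged. A violation of (iii) would give two such paths that start in one order and end in the other. They would share a cell, which is impossible. So (iii) holds for $X_n$, and it is a closed condition in $\HH$.

For (iv), restrict the paths in \eqref{sym} for $A^i_j\to B^i_j$ to cells whose scaled position is within distance less than $\ell$ of $I_j$. The restricted events are independent for different $j$. Each restricted relation implies the unrestricted one. As in Proposition \ref{ordered}, their probabilities are those of last passage percolation with and without the restriction. By (L5), these differ by at most $\pi_j+o(1)$. Replacing all the relations by restricted ones, on both sides of the comparison in (iv), gives the stated bound.

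Every subsequential limit thus satisfies (i)--(iv), and uniqueness completes the proof.
\end{proof}

We now state the result in the form asked for in \cite{DZ}. A TASEP height function $H:\Z\to\Z$ has increments $\pm1$, and $x+H(x)$ is even. Attach an independent rate one clock to each pair $(x,h)$ with even sum. A local maximum at $x$ drops by $2$ when the clock of $(x,H(x))$ rings. Put
\[
H^\eps_t(x)=\eps^{1/2}H_{2\eps^{-3/2}t}(2\eps^{-1}x)+\eps^{-1}t .
\]

\begin{cor}\label{tasep}
Run finitely many copies of TASEP with the same clocks, from rational rescaled times $s_i$. Suppose that the deterministic initial data $H^{\eps,i}_{s_i}$ converge locally uniformly to continuous functions $f_i$ and are bounded above by $C(1+|x|)$. Then, jointly over $i$ and rational $(y,t)$ with $t>s_i$,
\[
H^{\eps,i}_t(y)\Longrightarrow\Phi_{s_i,t}f_i(y)\qquad(\eps\to0),
\]
where $\Phi$ is given by one KPZ web. Copies started from narrow wedges at points $p$ converge jointly with these to the surfaces $h_p$.
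\end{cor}

\begin{proof}
Identify the cell $(i,j)$ with $(x,h)=(i-j,-i-j)$, and call it unfilled while $H(x)\ge h$. The dynamics is then \eqref{rec}. With $n=\eps^{-3/2}/2$, the inequality $H^\eps_t(y)\ge b$ says that a lattice point with scaled coordinates $(y,t,b)+o(1)$ is unfilled. For a narrow wedge this is exactly the relation $\lto$. Since rounding is harmless, Theorem \ref{conv} gives the last assertion.

For general data, take a joint subsequential limit of the heights and of $X_n$. By the meaning of $\lto$, the limit of $H^{\eps,i}_t(y)$ is at least $\Phi_{s_i,t}f_i(y)$. By the convergence of a single TASEP \cite{MQR} and the variational formula \cite{NQR}, it has the law of $f_i\diamond\LL_{s_i,t}(y)$. So the two are a.s.\ equal.
\end{proof}

Finally we show that the limit coalesces, as the Brownian web does.

\begin{prop}\label{coal}
Let $h^\delta$ be the surface of $(0,0,\delta)$ in the KPZ web. Then
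\[
\P\big(h^\delta(0,1)=h^0(0,1)\big)\to1\qquad\text{as }\delta\downarrow0.
\]
Equivalently, by scaling, $\P(h^1(0,t)=h^0(0,t))\to1$ as $t\to\infty$.
\end{prop}

\begin{proof}
For $f$ bounded above and an interval $J$,
\begin{equation}\label{origin}
\P\big(\Phi_{s,1}f(0)>\Phi_{s,1}(f|_J)(0)\big)\le\P\big(f|_{J^c}\diamond\LL_{s,1}(0)\ge f|_J\diamond\LL_{s,1}(0)\big).
\end{equation}
Indeed, on the lattice, the surfaces of a finite set and of its part over $J$ agree at a cell whenever the $\tilde\omega$-geodesic of the former starts over $J$. Pass to the limit by Theorem \ref{conv}, and then exhaust the points below $f$.

Let $E$ be the decreasing intersection of the events $\{h^\delta(0,1)>h^0(0,1)\}$, and fix $\eta>0$. Put $s=\delta^3$ and $J=[-M\delta^2,M\delta^2]$. Let $B_s$ be the event that, at time $s$,
\[
h^\delta=h^0\text{ on }J,\qquad h^\delta(0)\ge-H\delta,\qquad h^\delta(x)\le H\delta-\frac{x^2}{2s}\ \text{ for all }x.
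\]
By scaling, its probability does not depend on $s$. We check that it is positive for a fixed large $H$ and every $M$.

Use \eqref{nest}, which gives $h^0\le h^\delta\le h^0\vee(\delta+\LL_2(0,0;\cdot,s))$. By (L2), with probability at least $1/2$ the surface $h^0$ satisfies the last two bounds and exceeds $-H'\delta$ on $J$, for some $H'=H'(M)$. Independently, $\delta+\LL_2(0,0;\cdot,s)$ has positive probability of satisfying the last bound while staying below $-H'\delta$ on $J$. This follows from (L1), (L2) and (L4), as in the proof of \eqref{create}.

On $B_s$, the event $E$ implies the event on the left of \eqref{origin} with $f=h^\delta(\cdot,s)$. The right side of \eqref{origin} is then at most
\[
\P\Big(\sup_{|x|>M\delta^2}\Big\{\LL(x,s;0,1)-\LL(0,s;0,1)-\frac{x^2}{2s}\Big\}\ge-2H\delta\Big).
\]
For large $M$ this is at most $\eta$, for all small $s$. To see this, use (L3) and Brownian scaling for $|x|\le1$, and (L2) for $|x|>1$.

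Let $\F_s$ be generated by the flow between times $0$ and $s$. We have shown that $\P(E\mid\F_s)\le\eta$ with probability bounded away from $0$ as $s\downarrow0$. By Lemma \ref{basic}(c), $E$ can be approximated in probability by events that involve only times bounded away from $0$. So (ii) gives $\P(E\mid\F_s)\to\P(E)$ in probability. Hence $\P(E)\le\eta$, and $\eta$ was arbitrary.
\end{proof}

\begin{rmk}
Two questions are left open. In the Brownian web, the paths started from a bounded interval occupy finitely many points at any later time \cite{FINR1}. Proposition \ref{coal} shows that $a\mapsto h_{(0,0,a)}(0,1)$ is a.s.\ constant near any fixed $a$, but we have not proved that its jumps are locally finite. We also expect the partially asymmetric process with independent clocks to converge to the KPZ web. Our proof does not cover it, because it has no path representation like \eqref{sym}.
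\end{rmk}

\end{document}
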